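\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem*{ex*}{Example}

\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\an}{\operatorname{an}}
\newcommand{\lin}{\operatorname{le}}
\newcommand{\eps}{\varepsilon}

\title{Linear extensions and largest antichains of the partition lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the lattice of partitions of an $n$-element set. The size $d_n$
of its largest antichain, the subject of a question of Rota, is known up to a
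constant factor. We give an asymptotic equivalent of $d_n$, in which the
constant is a periodic function defined by an explicit convex quadratic
program. We also show that the lattice has $2^{(1+o(1))d_n}$ antichains and
$((\e^{-3/2}+o(1))\,d_n)^{B_n}$ linear extensions, where $B_n$ is the Bell
number. The three upper bounds come from one random chain, built from the dual
of the quadratic program.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Three basic parameters of a finite poset $P$ are the size $d(P)$ of its
largest antichain, the number $\an(P)$ of its antichains and the number
$\lin(P)$ of its linear extensions. For the Boolean lattice, the rank function
governs all three. Sperner's theorem says that the largest rank is a largest
antichain, and Kleitman~\cite{Kl} proved that $\log_2\an(P)\sim d(P)$.
Brightwell and Tetali~\cite{BT}, sharpening a bound of Sha and
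Kleitman~\cite{SK}, proved that $\log \lin(P)=|P|\,(\log d(P)-3/2+o(1))$. To
this precision it is enough to count the extensions which list the ranks one
after the other. For a general poset, Kahn and Kim~\cite{KK} express
$|P|^{-1}\log\lin(P)$ through graph entropy, with an additive error of at most
one. We refer to the book of Engel~\cite{En} for an overview of Sperner theory.

We study the lattice $\Pi_n$ of partitions of $\{1,\ldots,n\}$, ordered by
refinement. It has $B_n$ elements, and its ranks have sizes $S(n,k)$, the
Stirling numbers of the second kind. Rota~\cite{Ro} asked whether $d(\Pi_n)$
equals $S_n^*=\max_k S(n,k)$. Canfield~\cite{Ca78} showed that this fails for
large $n$, and Shearer~\cite{Sh} gave a simpler counterexample. Following the
Gaussian approach of Harper~\cite{Ha85}, Canfield and Harper~\cite{CH} proved
that $d(\Pi_n)/S_n^*$ grows like a power of $n$. Their lower bounds and the
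upper bound of Canfield~\cite{Ca98} give the order of magnitude:
\begin{equation}\label{eq:known}
 c_1\le \frac{d(\Pi_n)/S_n^*}{n^{\nu}(\log n)^{-\nu-1/4}}\le c_2,
 \qquad \nu=\frac12-\frac{\e\log 2}{4}\approx 0.029,
\end{equation}
for two positive constants $c_1,c_2$; see also Blinovsky and
Harper~\cite{BH}. To our knowledge, no asymptotic equivalent of $d(\Pi_n)$ has
been obtained, and the analogues for $\Pi_n$ of the theorems of \cite{Kl} and
\cite{BT} are not known.

The purpose of this paper is to settle these three questions. For
$\theta\in\R$, set
\[
 \Psi(\theta)=\inf\left\{\sum_{k\in\Z}\Big(\frac4\e\Big)^{k-\theta}u_k^2
 +\frac1{\sqrt2}\sum_{s\in\Z}\Big(\frac2\e\Big)^{s-2\theta}v_s^2\right\},
\]
where the infimum is over real sequences such that $u_k+u_l+v_{k+l}\ge1$ for
all $k,l\in\Z$. The function $\Psi$ is positive, continuous and $1$-periodic.
Our main result is Theorem~\ref{theo:main}, which reads as follows.

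\begin{theo*}
Define $r$ by $r\e^r=n$, and set $t=\e r/4$ and
$\sigma_n^2=4^t\,\Psi(t)/\sqrt{2\pi t}$. As $n\to\infty$:
\begin{itemize}
\item $d(\Pi_n)\sim B_n/(\sqrt{2\pi}\,\sigma_n)$;
\item $\log_2\an(\Pi_n)\sim d(\Pi_n)$;
\item $\log\lin(\Pi_n)=B_n\left(\log d(\Pi_n)-3/2+o(1)\right)$.
\end{itemize}
\end{theo*}

Since $S_n^*\sim B_n r/\sqrt{2\pi n}$, see Harper~\cite{Ha67}, the first
statement identifies the ratio in \eqref{eq:known}:
\begin{equation}\label{eq:ratio}
 \frac{d(\Pi_n)}{S_n^*}\sim
 \frac{(\pi\e/2)^{1/4}}{\sqrt{\Psi(\e r/4)}}\; n^\nu(\log n)^{-\nu-1/4}.
\end{equation}
The last two statements have the same form as for the Boolean lattice, but the
ranks no longer account for them. For instance, the extensions which list the
ranks in turn number at most $(S_n^*)^{B_n}$, so their proportion is at most
$n^{-(\nu+o(1))B_n}$. Corollary~\ref{cor:families} extends the first statement
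to unions of antichains.

We have no closed form for $\Psi$, and we do not prove that it is
non-constant. Lemmas~\ref{lem:dual} and~\ref{lem:primal} approximate it from
both sides, to any precision, by programs with finitely many variables.

\begin{ex*}
We use the functionals $\ce_\theta$ and $Q_\theta$ of Section~\ref{sec:qp-def},
with $\rho=4/\e$ and $\tau=2/\e$. The sequences $u_k=(6-k)_+/17$ and
$v_s=(s+5)_+/17$ satisfy the constraints. Summing the series gives
\[
 \Psi(\theta)\le\ce_\theta(u,v)\le 1.219\,\rho^{-\theta}+0.786\,\tau^{-2\theta}.
\]
For the uniform distribution $c$ on the $105$ pairs $(k,l)$ with $k\le5$,
$l\le5$ and $k+l\ge-3$, we get
\[
 1/\Psi(\theta)\le Q_\theta(c)\le 0.374\,\rho^{\theta}+0.214\,\tau^{2\theta}.
\]
Both bounds are convex in $\theta$. Their values at $\theta=\pm1/2$ and
periodicity give $1.63\le\Psi\le2.08$ on $\R$. The constant in
\eqref{eq:ratio} therefore lies between $0.99$ and $1.13$.
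\end{ex*}

For the lower bounds, we slice $\Pi_n$ along a linear function of the numbers
of blocks of each size, chosen to have small variance. This method, and the
role of the block sizes $\e r/4$ and $\e r/2$, are due to Harper and Canfield
\cite{Ha85,CH,Ca98}. For powers of a fixed poset, the fact that a minimal
variance gives the width asymptotically goes back to Alekseev~\cite{Al}, see
also \cite{En}.

For the upper bounds, we use a random chain, as in Lubell's proof~\cite{Lu} of
Sperner's theorem. The main new step is its construction: it cycles through
several kinds of merges, with frequencies given by the dual program, and this
makes the constants match. To pass from the chain to counting, we apply the
container algorithm of Kleitman and Winston~\cite{KW} to order ideals.
Containers were used for antichains by Balogh, Treglown and Wagner~\cite{BTW},
and were combined with random chains by Noel, Scott and Sudakov~\cite{NSS}.
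Applying them to many initial segments of a linear extension at once removes
the additive error left by \cite{KK}.

Section~\ref{sec:not} fixes the notations. Section~\ref{sec:count} proves the
counting bounds for a general poset, and Section~\ref{sec:qp} studies the
quadratic program. In Section~\ref{sec:main}, we state the properties of the
slicing function and of the random chain, and deduce the main theorem. The two
constructions are carried out in Section~\ref{sec:proofs}.
Section~\ref{sec:overview} lists the notations.

\section{Notations and definitions}\label{sec:not}

Logarithms are natural unless a base is shown. We write $\varphi$ and $\Phi$
for the standard normal density and distribution function.

\subsection{Posets and random chains}
Let $P$ be a finite poset. An ideal is a subset closed downwards. Taking
maximal elements is a bijection from ideals to antichains. For an integer
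$D\ge1$, a set $U\subset P$ is \emph{$D$-sparse} if each element of $U$ is
strictly below fewer than $D$ elements of $U$.

A \emph{random chain} of size $\ell$ is a random sequence
$\bC=(x_1<\cdots<x_\ell)$ in $P$. We set
\[
 w(x)=\P(x\in\bC),\qquad w(U)=\sum_{x\in U}w(x)=\E|\bC\cap U|.
\]
Thus $w(P)=\ell$, and $w(U)\le1$ if $U$ is an antichain. The chain is
\emph{$\kappa$-spread} if, for all $1\le i<\ell$ and $y\in P$, almost surely
\[
 \P\big(y\in\{x_{i+1},\ldots,x_\ell\}\mid x_1,\ldots,x_i\big)\le\kappa.
\]

\subsection{The quadratic program}\label{sec:qp-def}
Let $\rho=4/\e>1$ and $\tau=2/\e<1$. For $\theta\in\R$ and $k,s\in\Z$, let
\[
 a_k=a_k(\theta)=\rho^{k-\theta},\qquad
 b_s=b_s(\theta)=2^{-1/2}\tau^{s-2\theta}.
\]
A pair $(u,v)$ of real sequences indexed by $\Z$ is \emph{admissible} if
$u_k+u_l+v_{k+l}\ge1$ for all $k,l$. Then $\Psi(\theta)$ is the infimum over
admissible pairs of
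\[
 \ce_\theta(u,v)=\sum_k a_ku_k^2+\sum_s b_sv_s^2.
\]
For a finitely supported probability $c=(c_{kl})$ on $\Z^2$, we set
\[
 \alpha_k=\sum_l(c_{kl}+c_{lk}),\qquad \beta_s=\sum_{k+l=s}c_{kl},\qquad
 Q_\theta(c)=\sum_k\frac{\alpha_k^2}{a_k}+\sum_s\frac{\beta_s^2}{b_s}.
\]

\subsection{Partitions and their types}
In $\Pi_n$, we write $x<y$ if $y$ is obtained from $x$ by merging blocks. The
\emph{type} of $x$ is $N=(N_j,\ j\ge1)$, where $N_j$ counts the blocks of size
$j$. The types are the sequences of non-negative integers with
$\sum jN_j=n$. The partitions of a given type form one orbit of the symmetric
group, of size $n!/\prod_j (j!)^{N_j}N_j!$. Functions on $\Pi_n$ are viewed as
random variables under the uniform distribution. We set
\[
 r\e^r=n,\qquad \lambda_j=\frac{r^j}{j!},\qquad t=\frac{\e r}4,\qquad
 m=\lfloor t\rfloor,\qquad \Lambda=\frac{4^t}{\sqrt{2\pi t}},
\]
so that $\sigma_n^2=\Lambda\Psi(t)$. Since $4^t=(n/r)^{1-2\nu}$, we have
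$\Lambda=n^{1-2\nu+o(1)}$.

Stirling's formula gives $\lambda_j\sim(4t/j)^j/\sqrt{2\pi j}$ as
$j\to\infty$. Hence, for fixed $k$ and $s$,
\begin{equation}\label{eq:local}
 \lambda_{m+k}\sim\Lambda\,a_k(t-m),\qquad
 \lambda_{2m+s}\sim\Lambda\,b_s(t-m).
\end{equation}
As $\lambda_{j+1}/\lambda_j=r/(j+1)$, and $\e/4$ and $2/\e$ are less than
$3/4$, we also have, uniformly in $j$,
\begin{equation}\label{eq:tails}
 \lambda_j=O\big(\Lambda(3/4)^{m-j}\big)\ \text{ for } j\le m,\qquad
 \lambda_j=O\big(\Lambda(3/4)^{j-2m}\big)\ \text{ for } j\ge 2m.
\end{equation}

\section{Counting with a random chain}\label{sec:count}

In this section, $P$ is any poset with $B$ elements and $\bC$ is a
$\kappa$-spread random chain of size $\ell$. We fix an integer $D\ge1$ with
$\kappa D<1$, and set
\[
 \gamma=\frac1{1-\kappa D},\qquad \Gamma=\frac BD\log(\e D).
\]

\begin{lem}\label{lem:sparse}
If $U$ is $D$-sparse, then $w(U)\le\gamma$.
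\end{lem}

\begin{proof}
Every point of $\bC\cap U$ but the last is followed by another point of $U$.
Given $x_1,\ldots,x_i$ with $x_i\in U$, fewer than $D$ elements of $U$ can
occur later, each with probability at most $\kappa$. Hence
$w(U)\le1+\kappa D\,w(U)$.
\end{proof}

\begin{lem}\label{lem:cont}
There is a family of at most $\e^\Gamma$ pairs $(I^-,U)$, with $U$ a
$D$-sparse set, such that every ideal $I$ satisfies
$I^-\subset I\subset I^-\cup U$ for one of them.
\end{lem}

\begin{proof}
Fix a numbering of $P$ and an ideal $I$. Start from $U=P$ and
$I^-=F=\emptyset$. While $U$ is not $D$-sparse, let $x$ be the first element of
$U$ which is below at least $D$ elements of $U$. If $x\in I$, move $x$ from $U$
to $I^-$. Otherwise, add $x$ to $F$, and remove from $U$ both $x$ and all the
elements above it. None of these belongs to $I$. So
$I^-\subset I\subset I^-\cup U$ holds throughout, and in the end $U$ is
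$D$-sparse and $|F|\le B/D$.

An examined element is outside $I$ exactly when it belongs to the final set
$F$. Thus $F$ determines the whole run. The number of subsets of $P$ of size at
most $B/D$ is at most $(\e D)^{B/D}$.
\end{proof}

\begin{prop}\label{prop:count}
Let $G\subset P$ be non-empty with $w_*=\min_G w>0$, and let $1\le K\le B$ be
an integer. Then:
\begin{align}
 d(P)&\le |P\setminus G|+1/w_*,\label{eq:up-d}\\
 \log_2\an(P)&\le \Gamma/\log 2+|P\setminus G|+\gamma/w_*,\label{eq:up-an}\\
 \log\lin(P)&\le K\Gamma+K\log\big(\lceil B/K\rceil!\big)
   +|P\setminus G|\log K
   +\sum_{x\in G}\log\frac{\ell+\gamma K}{|G|\,w(x)}.\label{eq:up-le}
\end{align}
\end{prop}

\begin{proof}
Any set $U$ satisfies $|U|\le|P\setminus G|+w(U)/w_*$. For an antichain, this
gives \eqref{eq:up-d}. A pair $(I^-,U)$ from Lemma~\ref{lem:cont} accounts for
at most $2^{|U|}$ ideals, so Lemma~\ref{lem:sparse} gives \eqref{eq:up-an}.

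Split the positions $1,\ldots,B$ into $K$ consecutive intervals, each of length
at most $\lceil B/K\rceil$. Given a linear extension, let
$f(x)\in\{1,\ldots,K\}$ be the index of the interval which contains $x$. At
most $(\lceil B/K\rceil!)^K$ extensions share the same function $f$. For
$1\le k<K$, the set $I_k=\{f\le k\}$ is an ideal, and Lemma~\ref{lem:cont}
assigns to it a pair $(I_k^-,U_k)$. There are at most $\e^{K\Gamma}$ sequences
of pairs.

Fix one such sequence, and let $\mu(x)$ be the number of $k$ with $x\in U_k$.
If $x\notin U_k$, the pair $(I_k^-,U_k)$ decides whether $f(x)\le k$. So if
$i<i'$ are two possible values of $f(x)$, then $x\in U_k$ for all
$i\le k<i'$. Thus $f(x)$ has at most $1+\mu(x)\le K$ possible values.
Lemma~\ref{lem:sparse} gives
\[
 \sum_{x\in G}w(x)(1+\mu(x))\le w(P)+\sum_{k<K}w(U_k)\le \ell+\gamma K.
\]
By the inequality of arithmetic and geometric means, the number of possible
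functions $f$ is at most
\[
 K^{|P\setminus G|}\prod_{x\in G}(1+\mu(x))\le
 K^{|P\setminus G|}\prod_{x\in G}\frac{\ell+\gamma K}{|G|\,w(x)}.
\]
This proves \eqref{eq:up-le}.
\end{proof}

\section{The quadratic program and its dual}\label{sec:qp}

Averaging the constraints with respect to $c$ and using the Cauchy--Schwarz
inequality, we get, for every admissible pair,
\begin{equation}\label{eq:weak}
 1\le\sum_k\alpha_ku_k+\sum_s\beta_sv_s\le
 \sqrt{\ce_\theta(u,v)\,Q_\theta(c)}.
\end{equation}

\begin{lem}\label{lem:psi}
The function $\Psi$ is finite, positive, continuous and $1$-periodic.
\end{lem}

\begin{proof}
The pair $u_k=\mathbf 1_{\{k<0\}}$, $v_s=\mathbf 1_{\{s\ge0\}}$ is admissible,
and $\ce_\theta(u,v)$ is finite. Positivity follows from \eqref{eq:weak}.
Shifting the index of $u$ by one and that of $v$ by two preserves
admissibility and turns $\ce_\theta$ into $\ce_{\theta+1}$. Finally,
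$\log a_k$ and $\log b_s$ are $1$-Lipschitz functions of $\theta$, hence so is
$\log\Psi$.
\end{proof}

\begin{lem}\label{lem:dual}
The infimum of $Q_\theta(c)$ over finitely supported probabilities $c$ with
rational entries is $1/\Psi(\theta)$.
\end{lem}

\begin{proof}
Let $c^M$ minimize $Q_\theta$ among the probabilities on $\{-M,\ldots,M\}^2$,
and let $q_M=Q_\theta(c^M)$. With the sequences $\alpha,\beta$ of $c^M$, set
$u_k^M=\alpha_k/(a_kq_M)$ and $v_s^M=\beta_s/(b_sq_M)$. The derivative of
$Q_\theta$ at $c^M$ towards the Dirac mass at $(k,l)$ is
\[
 2q_M\,(u^M_k+u^M_l+v^M_{k+l}-1),
\]
and it is non-negative for $|k|,|l|\le M$. Moreover
$\ce_\theta(u^M,v^M)=1/q_M\le\Psi(\theta)$ by \eqref{eq:weak}, so each
coordinate is bounded in $M$. A subsequence of $(u^M,v^M)$ therefore converges
pointwise to an admissible pair. Since $q_M$ is non-increasing, Fatou's lemma
gives $\Psi(\theta)\le\lim 1/q_M$. Hence $q_M\to1/\Psi(\theta)$. Rational
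entries suffice by continuity.
\end{proof}

\begin{lem}\label{lem:primal}
For $\eps>0$, there are an integer $M\ge1$ and an admissible pair with values
in $[0,1]$ such that $\ce_\theta(u,v)\le\Psi(\theta)+\eps$ and
\begin{equation}\label{eq:ends}
 (u_k,v_k)=(1,0)\ \text{ for } k<-M,\qquad
 (u_k,v_k)=(0,1)\ \text{ for } k>M.
\end{equation}
\end{lem}

\begin{proof}
Start from an admissible pair with $\ce_\theta\le\Psi(\theta)+\eps/2$.
Projecting all its values on $[0,1]$ preserves admissibility and does not
increase $\ce_\theta$. As $a_k\to\infty$ when $k\to+\infty$ and $b_s\to\infty$
when $s\to-\infty$, the supremum $\eta_M$ of the values $u_k$, $k>M$, and
$v_s$, $s<-M$, tends to $0$. For large $M$, replace these values by $0$, divide
the pair by $1-3\eta_M$, and project on $[0,1]$ again. Then raise to $1$ the
values $u_k$, $k<-M$, and $v_s$, $s>M$. The resulting pair is admissible and
satisfies \eqref{eq:ends}, and
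\[
 \ce_\theta(u,v)\le\frac{\Psi(\theta)+\eps/2}{(1-3\eta_M)^2}
 +\sum_{k<-M}a_k+\sum_{s>M}b_s.
\]
This is at most $\Psi(\theta)+\eps$ for $M$ large enough.
\end{proof}

\section{Antichains and linear extensions of the partition lattice}
\label{sec:main}

It is enough to prove our asymptotic statements along sequences of integers
$n$ for which $t-m$ converges, since every sequence has such a subsequence.
\emph{From now on, $n$ runs along a sequence with $t-m\to\theta\in[0,1]$.} By
Lemma~\ref{lem:psi}, we then have $\sigma_n^2\sim\Lambda\Psi(\theta)$.

The next two propositions are proved in Sections~\ref{sec:proof-slice}
and~\ref{sec:proof-chain}. In both, $\eps\in(0,1/2)$ is fixed, $n$ is large
enough, and the implied constants may depend on $\eps$ and $\theta$.

\begin{prop}\label{prop:slice}
There are functions $X:\Pi_n\to\R$ and numbers $V\le(1+\eps)\sigma_n^2$, with
$V\to\infty$, such that:
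\begin{itemize}
\item[(i)] $x<y$ implies $X(y)\ge X(x)+1$;
\item[(ii)] $X/\sqrt V$ converges in distribution to the standard normal law,
and $\E X^2\le(1+o(1))V$.
\end{itemize}
\end{prop}

\begin{prop}\label{prop:chain}
There are sets $G\subset\Pi_n$, functions $Y:\Pi_n\to\R$ and random chains
$\bC$ in $\Pi_n$ such that:
\begin{itemize}
\item[(i)] $|\Pi_n\setminus G|\le B_n/n$, and $Y$ converges in distribution to
the standard normal law;
\item[(ii)] $\bC$ has size $\ell=O(\Lambda^{1/2}\log^2n)$ and is
$\kappa$-spread with $\kappa=O(\Lambda^{-1}\log^4n)$;
\item[(iii)] for all $x\in G$, we have
$B_n\,w(x)\ge(1-\eps)\sqrt{2\pi}\,\sigma_n\,\e^{Y(x)^2/2}$.
\end{itemize}
\end{prop}

\begin{theo}\label{theo:main}
As $n\to\infty$, we have:
\begin{itemize}
\item[(a)] $d(\Pi_n)\sim B_n/(\sqrt{2\pi}\,\sigma_n)$;
\item[(b)] $\log_2\an(\Pi_n)\sim d(\Pi_n)$;
\item[(c)] $\log\lin(\Pi_n)=B_n\left(\log d(\Pi_n)-3/2+o(1)\right)$.
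\end{itemize}
\end{theo}

\begin{proof}
We begin with the lower bounds. By Proposition~\ref{prop:slice}, the slices
$W_i=\{i\le X<i+1\}$, $i\in\Z$, are antichains. For fixed $\eta>0$, the set
$\{|X|\le\eta\sqrt V\}$ has $(2\Phi(\eta)-1+o(1))B_n$ elements, and it is
covered by at most $2\eta\sqrt V+2$ slices. Letting $n\to\infty$ and then
$\eta\to0$, we get
\[
 \log_2\an(\Pi_n)\ge d(\Pi_n)\ge
 (1-o(1))\frac{B_n}{\sqrt{2\pi(1+\eps)}\,\sigma_n}.
\]
Listing the slices in increasing order, each one in an arbitrary order, gives a
linear extension. Since $k!\ge(k/\e)^k$, this yields
\[
 \log\lin(\Pi_n)\ge\sum_i\log(|W_i|!)\ge B_n(\log B_n-1-h),
\]
where $h$ is the Shannon entropy of $\lfloor X\rfloor$. It is also the
differential entropy of $\lfloor X\rfloor+\xi$, with $\xi$ independent and
uniform on $[0,1]$. This variable is within $1$ of $X$, so its second moment is
at most $(1+o(1))V$. The normal law has maximal entropy for a given second
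moment, hence $h\le\frac12\log(2\pi\e V)+o(1)$. Therefore
\begin{equation}\label{eq:low-le}
 \frac{\log\lin(\Pi_n)}{B_n}\ge
 \log\frac{B_n}{\sqrt{2\pi(1+\eps)}\,\sigma_n}-\frac32-o(1).
\end{equation}

For the upper bounds, we apply Proposition~\ref{prop:count} to the chain of
Proposition~\ref{prop:chain}, with $D=\lceil\Lambda^{3/4}\rceil$ and
$K=\lceil\Lambda^{2/3}\rceil$. Then $\gamma\to1$, $\ell=o(K)$ and
$K\Gamma=o(B_n)$. Both $\Gamma$ and $|\Pi_n\setminus G|$ are
$o(B_n/\sigma_n)$. So \eqref{eq:up-an} gives
\[
 d(\Pi_n)\le\log_2\an(\Pi_n)\le
 (1+o(1))\frac{B_n}{(1-\eps)\sqrt{2\pi}\,\sigma_n}.
\]
Letting $\eps\to0$ proves (a) and (b).

We have $K\log(\lceil B_n/K\rceil!)=B_n\log(B_n/K)-B_n+o(B_n)$,
$\ell+\gamma K\sim K$ and $|G|\sim B_n$. The terms in $\log K$ cancel in
\eqref{eq:up-le}, which becomes
\[
 \log\lin(\Pi_n)\le B_n\log B_n-B_n-\sum_{x\in G}\log(B_nw(x))+o(B_n).
\]
Property (i) and Fatou's lemma give $\sum_{x\in G}Y(x)^2\ge(1-o(1))B_n$. We
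also have $|\Pi_n\setminus G|\log\sigma_n=o(B_n)$. Property (iii) then gives
\[
 \frac{\log\lin(\Pi_n)}{B_n}\le
 \log\frac{B_n}{(1-\eps)\sqrt{2\pi}\,\sigma_n}-\frac32+o(1).
\]
Together with \eqref{eq:low-le} and (a), this proves (c) as $\eps\to0$.
\end{proof}

\begin{cor}\label{cor:families}
Fix $y>0$. The largest union of $\lfloor 2y\sigma_n\rfloor$ antichains of
$\Pi_n$ has $(2\Phi(y)-1+o(1))B_n$ elements.
\end{cor}

\begin{proof}
For the lower bound, take consecutive slices $W_i$ centered at $0$, and let
$\eps\to0$. Conversely, such a union $F$ satisfies $w(F)\le2y\sigma_n$. Using
$1\le z+(1-z)_+$ with $z=\e^{(Y(x)^2-y^2)/2}$, and then
Proposition~\ref{prop:chain}, we get
\[
 \frac{|F\cap G|}{B_n}\le\frac{2y\varphi(y)}{1-\eps}
 +\E\big(1-\e^{(Y^2-y^2)/2}\big)_+.
\]
The last term converges to $2\Phi(y)-1-2y\varphi(y)$. Let $\eps\to0$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{The blocks of atypical size}
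Let $Z=(Z_j,\ j\ge1)$ be independent Poisson variables with means $\lambda_j$,
and let $T=\sum jZ_j$. The size of the orbits shows that the type of a uniform
partition is distributed as $Z$ given $T=n$. This is a standard representation,
see Arratia and Tavar\'e~\cite{AT}. In particular, the probability $p(N)$ of
the type $N$ is proportional to $\prod_j\lambda_j^{N_j}/N_j!$. We use the
formula of Moser and Wyman~\cite{MW}, in the form given in
\cite[Chapter VIII]{FS}:
\[
 B_n\sim\frac{n!\,\exp(\e^r-1)}{r^n\sqrt{2\pi r(r+1)\e^r}}.
\]
It gives
\begin{equation}\label{eq:MW}
 \P(T=n)=\exp(1-\e^r)\,\frac{r^nB_n}{n!}\sim\frac1{\sqrt{2\pi n(r+1)}}.
\end{equation}

\begin{lem}\label{lem:poisson}
Fix $M$, and let $R$ be the set of $j\ge1$ such that $j\le m+M$ or
$j\ge2m-M$. Uniformly over non-negative functions $g$ which depend only on the
coordinates in $R$, we have
\[
 \E\,g(N)\le(1+o(1))\,\E\,g(Z).
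\]
Moreover, let $(A_j)$ vanish outside $R$, and assume that
$V=\sum A_j^2\lambda_j$ is positive and finite, with
$\sum|A_j|^3\lambda_j=o(V^{3/2})$. Then $V^{-1/2}\sum A_j(N_j-\lambda_j)$
converges in distribution to the standard normal law, and its second moment is
at most $1+o(1)$.
\end{lem}

\begin{proof}
Let $T'=\sum_{j\notin R}jZ_j$. By independence,
\[
 \E\,g(N)\le\frac{\max_h\P(T'=h)}{\P(T=n)}\,\E\,g(Z).
\]
The variance of $T$ is $n(r+1)$. By \eqref{eq:local} and \eqref{eq:tails}, we
have $\sum_{j\in R}j^2\lambda_j=O(r^2\Lambda)=o(n)$. So the variance $V'$ of
$T'$ is equivalent to $n(r+1)$. Fourier inversion gives
\[
 \max_h\P(T'=h)\le\frac1{2\pi}\int_{-\pi}^{\pi}\e^{-\psi(\xi)}\,d\xi,
 \qquad \psi(\xi)=2\sum_{j\notin R}\lambda_j\sin^2(j\xi/2).
\]
Every $j\notin R$ is less than $2r$ for large $n$. So
$\psi(\xi)=(1+o(1))V'\xi^2/2$ uniformly for $|\xi|\le r^{-2}$, and this range
contributes at most $(1+o(1))(2\pi V')^{-1/2}$.

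For the other values of $\xi$, take $j=\lfloor r\rfloor$. Both $j$ and $j+1$
are outside $R$, and $\lambda_j$ and $\lambda_{j+1}$ are $n^{1-o(1)}$. Since
\[
 |\sin(\xi/2)|\le|\sin(j\xi/2)|+|\sin((j+1)\xi/2)|,
\]
we have $\psi(\xi)\ge n^{1-o(1)}$ for $r^{-2}\le|\xi|\le\pi$. This range is
negligible, and the first claim follows from \eqref{eq:MW}.

The first claim gives the bound on the second moment. It also shows that the
total variation distance between $(N_j)_{j\in R}$ and $(Z_j)_{j\in R}$ tends to
$0$. Finally, the logarithm of the characteristic function of
$V^{-1/2}\sum A_j(Z_j-\lambda_j)$ is
$-\xi^2/2+O(|\xi|^3V^{-3/2}\sum|A_j|^3\lambda_j)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:slice}}\label{sec:proof-slice}
By Lemma~\ref{lem:primal}, we can choose $M$ and an admissible pair with values
in $[0,1]$, satisfying \eqref{eq:ends} and
$\ce_\theta(u,v)<(1+\eps)\Psi(\theta)$. Assume $m>4M$, and set
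\[
 A_j=\begin{cases}
 2&\text{if } 1\le j\le m/2,\\
 u_{j-m}-v_{j-2m}&\text{if } m/2<j\le5m/2,\\
 -j^2&\text{if } j>5m/2.
 \end{cases}
\]
By \eqref{eq:ends}, we have $A_j=u_{j-m}\in[0,1]$ on $(m/2,3m/2]$, and
$A_j=-v_{j-2m}\in[-1,0]$ on $(3m/2,5m/2]$. Also $A_j=0$ for $m+M<j<2m-M$. We
claim that
\begin{equation}\label{eq:feas}
 A_i+A_j-A_{i+j}\ge1\qquad\text{for all } 1\le i\le j.
\end{equation}

If $i+j>5m/2$, we use that $A_h\ge-h^2$ for every $h\ge1$. The left side of
\eqref{eq:feas} is then at least $2ij$.

If $i+j\le5m/2$ and $i\le m/2$, then $A_i=2$. The ranges of values above show
that $A_{i+j}\le A_j+1$, which gives \eqref{eq:feas}.

If $i+j\le5m/2$ and $i>m/2$, then $i\le5m/4$, so $v_{i-2m}=0$. The left side of
\eqref{eq:feas} equals
\[
 (u_{i-m}+u_{j-m}+v_{i+j-2m})-(v_{j-2m}+u_{i+j-m}).
\]
If the second bracket vanishes, we conclude by admissibility. If $v_{j-2m}>0$,
then $j\ge2m-M$ and $i\le m/2+M$. Hence $u_{i-m}=v_{i+j-2m}=1$ and
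$u_{i+j-m}=0$. If $u_{i+j-m}>0$, then $i+j\le m+M$ and $i\le j<m/2+M$. Hence
$u_{i-m}=u_{j-m}=1$ and $v_{j-2m}=0$. In these two cases, the first bracket is
at least $2$ and the second is at most $1$. This proves \eqref{eq:feas}.

Set $X=-\sum_jA_j(N_j-\lambda_j)$ and $V=\sum_jA_j^2\lambda_j$. Merging two
blocks of sizes $i$ and $j$ increases $X$ by $A_i+A_j-A_{i+j}$, so (i) holds.
By \eqref{eq:tails}, we have $\sum_{j\le m/2}\lambda_j=o(\Lambda)$ and
$\sum_{j>5m/2}j^6\lambda_j=o(\Lambda)$. By \eqref{eq:local}, \eqref{eq:tails}
and dominated convergence, we get
\[
 V/\Lambda\to\ce_\theta(u,v)>0,\qquad \sum_j|A_j|^3\lambda_j=O(\Lambda).
\]
Thus $V\to\infty$ and $V\le(1+\eps)\sigma_n^2$ for large $n$, and (ii) follows
from Lemma~\ref{lem:poisson}. \qed

\subsection{Proof of Proposition \ref{prop:chain}}\label{sec:proof-chain}
By Lemma~\ref{lem:dual}, we can fix a rational probability $c$ on some square
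$\{-M,\ldots,M\}^2$, and $\eta>0$, such that
\begin{equation}\label{eq:choice}
 \e^{-\eta^2/2}\,Q_\theta(c)^{-1/2}>(1-\eps)\,\Psi(\theta)^{1/2}.
\end{equation}
Fix a periodic sequence $((k_h,l_h),\ h\in\Z)$ in which each pair $(k,l)$ has
frequency $c_{kl}$. Step $h$ of the chain will merge two blocks of sizes
$m+k_h$ and $m+l_h$. Only the sizes in
\[
 J=\{m+k:\ |k|\le M\}\cup\{2m+s:\ |s|\le2M\}
\]
are affected. For large $n$ this union is disjoint. The set $J$ has bounded
cardinality, and $\lambda_j$ is of order $\Lambda$ on $J$ by \eqref{eq:local}.

Define $\Delta_h\in\Z^J$ as follows: $\Delta_0=0$, and $\Delta_h-\Delta_{h-1}$
is the change of type caused by step $h$. Then $\sum_jj\Delta_{h,j}=0$ and, by
periodicity,
\begin{equation}\label{eq:drift}
 \Delta_h=h\delta+O(1),\qquad\text{where}\quad
 \delta_{m+k}=-\alpha_k,\quad\delta_{2m+s}=\beta_s.
\end{equation}
We define $\omega>0$ and the function $Y$ of the type by
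\[
 \frac1{\omega^2}=\sum_{j\in J}\frac{\delta_j^2}{\lambda_j},\qquad
 Y(N)=\omega\sum_{j\in J}\frac{\delta_j}{\lambda_j}(N_j-\lambda_j).
\]
By \eqref{eq:local}, we have $\omega^2\sim\Lambda/Q_\theta(c)$. Set
$\|N\|=\Lambda^{-1/2}\max_{j\in J}|N_j-\lambda_j|$, and let $G$ be the set of
partitions whose type satisfies $\|N\|\le\log n$.

\subsubsection*{Proof of (i)}
We apply Lemma~\ref{lem:poisson} with $2M$ in place of $M$. The coefficients
$\omega\delta_j/\lambda_j$ of $Y$ are $O(\Lambda^{-1/2})$, and the
corresponding $V$ equals $1$. So $Y$ is asymptotically standard normal. The
same lemma and the Chernoff bound for Poisson variables show that the
probability of $\|N\|>\log n$ is at most $\exp(-c_0\log^2n)$ for some $c_0>0$.
This proves (i).

\subsubsection*{The chain}
Let $E$ be the set of types with $\|N\|\le\log^2n$ and $|Y(N)|\le\eta$. By (i),
\begin{equation}\label{eq:pE}
 p(E)\to2\Phi(\eta)-1\le\frac{2\eta}{\sqrt{2\pi}}.
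\end{equation}
Let $H=\lceil\omega\log^2n\rceil$. Draw a type $N^0$ from $p$ conditioned on
$E$. For $|h|\le H$ and $j\in J$, we have
$N^0_j+\Delta_{h,j}=\lambda_j+O(\Lambda^{1/2}\log^2n)\ge\lambda_j/2$. In
particular, $N^0+\Delta_h$ is a type.

Choose $x_{-H}$ uniformly among the partitions of type $N^0+\Delta_{-H}$. For
$-H<h\le H$, obtain $x_h$ from $x_{h-1}$ by merging a uniformly chosen pair of
distinct blocks of sizes $m+k_h$ and $m+l_h$. Let $\bC=(x_{-H},\ldots,x_H)$.
Given $N^0$, the law of $x_h$ is invariant under the symmetric group. Hence it
is uniform on the partitions of type $N^0+\Delta_h$.

\subsubsection*{Proof of (ii)}
The size of $\bC$ is $2H+1$. Condition on $x_{-H},\ldots,x_h$, with $h<H$, and
fix $y\in\Pi_n$. If $y$ occurs later in the chain, then $y>x_h$, the partition
$y$ has at most $2H$ blocks fewer than $x_h$, and the next step merges two
blocks of $x_h$ contained in one block of $y$. At most $\binom{2H+1}2$ pairs of
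blocks of $x_h$ have this property. The next step is uniform among at least a
constant times $\Lambda^2$ pairs. So the conditional probability that $y$
occurs is $O(H^2/\Lambda^2)=O(\Lambda^{-1}\log^4n)$.

\subsubsection*{Proof of (iii)}
Let $x\in G$ have type $N$. All the estimates below are uniform in $x$. There
are $B_np(N)$ partitions of type $N$, so
\begin{equation}\label{eq:cover}
 B_n\,w(x)=\frac1{p(E)}\sum_{|h|\le H}\frac{p(N-\Delta_h)}{p(N)}\,
 \mathbf 1_E(N-\Delta_h).
\end{equation}
By \eqref{eq:drift}, we have $Y(N-\Delta_h)=Y(N)-h/\omega+O(1/\omega)$.
Consider the $(2\eta+o(1))\omega$ integers $h$ such that
\begin{equation}\label{eq:window}
 |h-\omega Y(N)|\le\eta\omega-\sqrt\omega.
\end{equation}
Since $Y(N)=O(\log n)$, they satisfy $h=O(\omega\log n)$ and
$\|N-\Delta_h\|=O(\log n)$. For large $n$, each of them therefore has
$|h|\le H$ and $N-\Delta_h\in E$.

By Stirling's formula, as $\lambda\to\infty$ and uniformly for
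$|k-\lambda|\le\lambda^{3/5}$,
\[
 \frac{\lambda^k}{k!}\sim\frac{\e^\lambda}{\sqrt{2\pi\lambda}}
 \exp\Big(-\frac{(k-\lambda)^2}{2\lambda}\Big).
\]
For $h$ as in \eqref{eq:window}, we deduce from this and \eqref{eq:drift} that
\begin{align*}
 \log\frac{p(N-\Delta_h)}{p(N)}
 &=\sum_{j\in J}
   \frac{2\Delta_{h,j}(N_j-\lambda_j)-\Delta_{h,j}^2}{2\lambda_j}+o(1)\\
 &=\frac h\omega\,Y(N)-\frac{h^2}{2\omega^2}+o(1)
 \ \ge\ \frac{Y(N)^2}2-\frac{\eta^2}2+o(1).
\end{align*}
In the second equality, the bounded term of \eqref{eq:drift} contributes
$O(\Lambda^{-1/2}\log n)$. Keeping only these values of $h$ in
\eqref{eq:cover} and using \eqref{eq:pE}, we obtain
\[
 B_n\,w(x)\ge(1-o(1))\,\sqrt{2\pi}\,\omega\,\e^{-\eta^2/2}\,\e^{Y(x)^2/2}.
\]
Since $\omega^2\sim\Lambda/Q_\theta(c)$ and
$\sigma_n^2\sim\Lambda\Psi(\theta)$, property (iii) follows from
\eqref{eq:choice}. \qed

\section{Overview of the notations}\label{sec:overview}

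\begin{itemize}
\item[-] $d(P)$, $\an(P)$, $\lin(P)$: size of the largest antichain, number of
antichains and number of linear extensions of $P$.
\item[-] $\Pi_n$, $B_n$, $S_n^*$: the partition lattice, its size and the size
of its largest rank.
\item[-] $N$, $p(N)$: a type and its probability under the uniform
distribution.
\item[-] $r$, $\lambda_j$: the solution of $r\e^r=n$ and the Poisson means
$r^j/j!$.
\item[-] $t$, $m$, $\Lambda$: the critical block size $\e r/4$, its integer
part, and $4^t/\sqrt{2\pi t}$.
\item[-] $\ce_\theta$, $Q_\theta$, $\Psi$: the primal and dual functionals, and
the infimum of $\ce_\theta$, see Section~\ref{sec:qp-def}.
\item[-] $\sigma_n$: the square root of $\Lambda\Psi(t)$.
\item[-] $\bC$, $w$, $\ell$, $\kappa$: a random chain, its inclusion
probabilities, its size and its spread.
\item[-] $X$, $Y$: the functions of Propositions~\ref{prop:slice}
and~\ref{prop:chain}.
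\end{itemize}

\end{document}
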